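\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=\textnormal{(}\textit{\roman*}\textnormal{)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Sharp $\ell^p$-improving inequalities for discrete spherical averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hughes and Kesler--Lacey proved that the average over the lattice points of a sphere in $\Z^d$ satisfies the scale-invariant $\ell^p\to\ell^{p'}$ inequality, up to an $\eps$-loss, for $\frac{d+1}{d-1}\le p\le2$. The inequality fails for $p<\frac{d+2}{d}$, and the range in between was left open. We prove it in the whole of this range, for every $d\ge4$. This determines all the $\ell^p\to\ell^q$ norms of the average up to an $\eps$-loss. For $d\ge6$ we also find, up to its boundary, the exact range of the $\ell^p$-improving and sparse bounds for the maximal function of Magyar, Stein and Wainger. It is a triangle, strictly larger than the region obtained by Kesler, Lacey and Mena.
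\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Averaging over a sphere improves integrability: by a theorem of Littman \cite{Li}, the spherical mean maps $L^{(d+1)/d}(\R^d)$ into $L^{d+1}(\R^d)$. Schlag \cite{Sc} and Schlag--Sogge \cite{SS} obtained the corresponding estimates for the supremum over radii in $[1,2]$. Lacey \cite{La} showed that these estimates govern the sparse bounds for the full spherical maximal function. In all three problems, a short list of examples determines the admissible exponents up to the boundary.

\subsection{Spherical averages on the integer lattice}
For $n\ge1$ let $S_n:=\{x\in\Z^d:|x|^2=n\}$, and for $R\in\{1,2,4,\dots\}$ put
\[
A_nf(y):=n^{1-\frac d2}\sum_{x\in S_n}f(y-x),\qquad M_Rf:=\sup_{R^2/4<n\le R^2}|A_nf|,\qquad Mf:=\sup_RM_Rf .
\]
It is classical that $|S_n|$ is comparable to $n^{d/2-1}$ when $d\ge5$. When $d=4$ one has $|S_n|\lesssim_\eps n^{1+\eps}$, and $|S_n|\ge8n$ for odd $n$. Magyar, Stein and Wainger \cite{MSW} proved that $M$ is bounded on $\ell^p(\Z^d)$ for $d\ge5$ and $p>\frac d{d-2}$, and Ionescu \cite{Io} treated the endpoint.

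The lattice version of Littman's theorem is the inequality
\begin{equation}\label{eq:improving}
\|A_nf\|_{p'}\lesssim_\eps n^{-\frac d2\left(\frac2p-1\right)+\eps}\|f\|_p .
\end{equation}
Hughes \cite{Hu} and Kesler--Lacey \cite{KL} proved it for $\frac{d+1}{d-1}\le p\le2$, building on Magyar's use of the Kloosterman refinement \cite{Ma}. A point mass shows that $p\ge\frac{d+2}d$ is necessary. To our knowledge the intermediate exponents have remained open in every dimension, although the sharp range is known for the discrete paraboloid \cite{DDL}.

Improving and sparse bounds for the maximal function were proved by Kesler \cite{Ke} and by Kesler, Lacey and Mena \cite{KLM}, who describe their bounds as conjecturally sharp. Their region of exponents $(\frac1p,\frac1q)$ is a quadrilateral, whose side on the line $p=\frac d{d-2}$ ends at $q=\frac d2$.

\subsection{Main results}
Our first result closes the gap for a single radius.

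\begin{theorem}[Spherical averages]\label{thm:single}
Let $d\ge4$, $1\le p\le q\le\infty$ and $\eps>0$. For every $n\ge1$,
\begin{equation}\label{eq:allnorms}
\|A_n\|_{\ell^p\to\ell^q}\lesssim_\eps n^\eps\Big(n^{-\frac d2\left(\frac1p-\frac1q\right)}+n^{-\frac{d-2}{2p}}+n^{-\frac{d-2}{2q'}}\Big).
\end{equation}
In particular, \eqref{eq:improving} holds for $\frac{d+2}d\le p\le2$. If $d\ge6$ and $\frac{d+2}d<p\le2$, then \eqref{eq:improving} holds with $\eps=0$.
\end{theorem}

If $d\ge5$, or if $d=4$ and $n$ is odd, each of the three terms in parentheses is also a lower bound for the norm, up to a constant. This is seen by testing on a cube of side comparable to $\sqrt n$, on $S_n$, and on a point.

Write $\av{f}_{Q,p}:=(|Q|^{-1}\sum_Q|f|^p)^{1/p}$. A family $\mathcal S$ of dyadic cubes is \emph{sparse} if there are pairwise disjoint sets $D_Q\subset Q$, $Q\in\mathcal S$, with $|D_Q|\ge|Q|/2$.

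\begin{theorem}[Maximal function]\label{thm:max}
Let $d\ge6$ and $\frac d{d-2}<p\le q<\frac{dp}2$. Then
\begin{equation}\label{eq:local}
\|M_Rf\|_q\lesssim R^{\frac dq-\frac dp}\|f\|_p,
\end{equation}
and for all finitely supported $f,g$ there is a sparse family $\mathcal S$ such that
\begin{equation}\label{eq:sparse}
\sum_{y\in\Z^d}Mf(y)|g(y)|\lesssim\sum_{Q\in\mathcal S}|Q|\,\av{f}_{3Q,p}\av{g}_{Q,q'} .
\end{equation}
For $1\le p<q\le\infty$, both statements fail if $p<\frac d{d-2}$ or $q>\frac{dp}2$.
\end{theorem}

On the line $p=\frac d{d-2}$ this triangle reaches $q=\frac{d^2}{2(d-2)}>\frac d2$, so the region of \cite{KLM} is not sharp when $d\ge6$. We do not settle Theorem \ref{thm:single} for $d=3$, Theorem \ref{thm:max} for $d=5$, or the remaining boundary cases of Theorem \ref{thm:max}.

Applying \eqref{eq:improving} to an indicator function gives a bound on repeated distances.

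\begin{corollary}
For $d\ge4$, a finite set $E\subset\Z^d$ contains $O_\eps\big(n^{\frac{d-2}{d+2}+\eps}|E|^{\frac{2d}{d+2}}\big)$ pairs of points at distance $\sqrt n$.
\end{corollary}

Both theorems rest on counting estimates. A \emph{configuration at scale $R$} consists of two nonempty sets $E,F\subset\Z^d$ in a common cube of side $3R$, together with integers $n(y)\in(R^2/4,R^2]$ for $y\in F$. Its number of incidences and its density are
\[
I:=\big|\{(x,y)\in E\times F:|x-y|^2=n(y)\}\big|,\qquad\delta:=\frac I{|E||F|}.
\]
We always assume $I>0$. We will prove that, for every $\eps>0$,
\begin{align}
\delta^{\frac{d+2}2}|E||F|&\lesssim_\eps R^{d-2+\eps}&&\text{if $d\ge4$ and $n(\cdot)$ is constant},\label{eq:count1}\\
\delta^{\frac d2}(\delta|E|)^{\frac d{d-2}}|F|&\lesssim_\eps R^{d+\eps}&&\text{if $d\ge6$}.\label{eq:count2}
\end{align}

The circle method, on which the earlier results are based, is effective when $\delta$ is small. It loses a power of $R$ when $\delta$ is close to $1$, and in that regime we study directly how translates of a sphere intersect. A similar analysis appears in the work of Gonz\'alez-Riquelme and Ismoilov \cite{GI} on the split cone in $\mathbb F_q^4$. They handle generic translates of the cone by Cauchy--Schwarz, identify the remaining intersections as unions of planes from two families, and finish with a product identity that links the two families.

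Here we intersect many translates at once. Generic tuples of centres are handled by double counting. Otherwise the centres crowd into a flat and their common neighbours into an orthogonal flat, and we control the product of the two lattice point counts. Choosing a flat in this way is familiar from incidence geometry \cite{AS,ET}, and incidence bounds have been applied to lattice spheres in \cite{BM,BD15,Mu}.

Section \ref{sec:geometry} contains the geometry. Section \ref{sec:circle} contains the circle method. There we split off a kernel that is pointwise small away from the sphere, as is done for toral eigenfunctions in \cite{BD13,Pe}. The two ingredients are combined in Sections \ref{sec:single} and \ref{sec:max}.

\section*{Notation}
We put $m:=d-2$, $e(t):=e^{2\pi it}$ and $t_+:=\max(t,0)$. An \emph{$i$-flat} is an affine subspace of dimension $i$. The scale $R$ is always a power of $2$. A dyadic cube $Q\subset\Z^d$ has side $\ell(Q)\ge1$, and $3Q$ is its concentric triple. Constants in $\lesssim$ may depend on $d$ and on fixed parameters such as $p,q,\eps$. We write $A\lessapprox B$ if $A\lesssim_\eps R^\eps B$ for every $\eps>0$. The divisor function is $\tau$. For $h\ne0$ we let $\tau_X(h)$ be the number of positive divisors of $h$ that are at most $X$, and we set $\tau_X(0):=0$.

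\section{Geometric structure of intersections of spheres}\label{sec:geometry}
We begin with a well-known count of lattice points.

\begin{lemma}\label{lem:flat}
Let $V\subset\R^d$ be an $i$-flat, $y\in\Z^d$ and $1\le n\le R^2$. Then $V$ contains $O(R^i)$ lattice points within distance $R$ of $y$, and
\[
|V\cap(y+S_n)|\lessapprox R^{(i-2)_+}.
\]
\end{lemma}

\begin{proof}
Some $i$ of the coordinates parametrize $V$, and each takes $O(R)$ values. This proves the first claim. The second is clear for $i\le1$, and fixing $i-2$ of these coordinates reduces the other cases to $i=2$.

We may then assume that $V\cap(y+S_n)$ contains three points $x_0,x_1,x_2$, which cannot be collinear. The integer vectors $a=x_1-x_0$ and $b=|a|^2(x_2-x_0)-(a\cdot(x_2-x_0))a$ are orthogonal and span the direction of $V$. A lattice point $x\in V$ is determined by the integers $u=(x-y)\cdot a$ and $v=(x-y)\cdot b$. On the sphere, $u^2/|a|^2+v^2/|b|^2$ is constant. Hence
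\[
(|b|^2u)^2+|a|^2|b|^2v^2=N
\]
for a fixed integer $1\le N\le(2R)^{O(1)}$. An imaginary quadratic field has at most $6\tau(N)\lessapprox1$ integers of norm $N$.
\end{proof}

In the two lowest dimensions we need the following known incidence theorems. The first is due to Fox, Pach, Sheffer, Suk and Zahl \cite{FPSSZ}, with the dependence on $t$ given in \cite[Theorem B.1]{BM}; see also \cite[\S3]{Mu}. The second is due to Elekes and T\'oth \cite{ET}.

\begin{proposition}\label{prop:known}
Let $P\subset\R^4$ be finite.
\begin{enumerate}
\item Let $\mathcal V$ be a finite set of spheres such that any three points of $P$ lie on at most $t\ge1$ of them. Then the number of incidences is $O_\eps\big(t(|P|^{\frac9{11}+\eps}|\mathcal V|^{\frac8{11}}+|P|+|\mathcal V|)\big)$.
\item There is an absolute constant $\gamma\in(0,\frac12]$ with the following property. The number of hyperplanes $W$ such that $|P\cap W|\ge k$, and no $2$-flat contains more than $\gamma|P\cap W|$ points of $P\cap W$, is $O(|P|^4k^{-5}+|P|^3k^{-3})$.
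\end{enumerate}
\end{proposition}

The next proposition is the geometric input to both theorems.

\begin{proposition}\label{prop:structure}
For every configuration at scale $R$ there is an index $i\in\{0,\dots,d\}$ with the following properties.
\begin{enumerate}
\item $\delta^{j+1}|E|\lessapprox R^{m-j}$ for every integer $0\le j\le\min(i,m)$.
\item $\delta|F|\lesssim R^i$.
\item If $n(\cdot)$ is constant, then $\delta|F|\lessapprox R^{(i-2)_+}$.
\item If $d=6$ and $i=3$, then $I\lessapprox R\,(\delta^{-4}+\delta^{-2}|F|)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $x\in E$ let $F_x:=\{y\in F:|x-y|^2=n(y)\}$. The points with $|F_x|\ge\delta|F|/2$ carry at least half of the incidences. For such a point, let $i(x)$ be the least $i$ for which some $i$-flat $V_x$ contains at least $\gamma^{d-i}|F_x|$ points of $F_x$. The value $i=d$ is always admissible. Put $Y_x:=F_x\cap V_x$. By minimality,
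\begin{equation}\label{eq:nondeg}
\text{every flat of dimension less than $i(x)$ contains fewer than $\gamma|Y_x|$ points of $Y_x$.}
\end{equation}
By pigeonholing, there are an index $i$ and a set $E'\subset E$ on which $i(x)=i$, such that
\begin{equation}\label{eq:popular}
\sum_{x\in E'}|Y_x|\gtrsim I,\qquad|Y_x|\gtrsim\delta|F|\quad(x\in E').
\end{equation}
The set $Y_x$ lies within distance $R$ of $x$, and it lies in $x+S_n$ if $n(\cdot)$ is constant. Lemma \ref{lem:flat} therefore gives $(ii)$ and $(iii)$.

Let $j\le\min(i,m)$. Choosing points one at a time and using \eqref{eq:nondeg}, we find at least $(|Y_x|/2)^{j+1}$ affinely independent ordered $(j+1)$-tuples in $Y_x$. Conversely, fix an affinely independent tuple $(y_0,\dots,y_j)$ in $F$. Subtracting the equations $|x-y_l|^2=n(y_l)$ from one another confines their common solutions to a $(d-j)$-flat. By Lemma \ref{lem:flat} there are $\lessapprox R^{m-j}$ solutions. Thus
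\[
I\,(\delta|F|)^j\lesssim\sum_{x\in E'}|Y_x|^{j+1}\lessapprox|F|^{j+1}R^{m-j},
\]
which is $(i)$.

Now let $d=6$ and $i=3$. Lift each $y\in F$ to $\tilde y:=(y,|y|^2-n(y))\in\R^7$, and call the resulting set $\tilde F$. Then $y\in F_x$ exactly when $\tilde y$ lies on the graph of the affine function $y\mapsto2x\cdot y-|x|^2$. Let $W_x$ be the part of this graph above $V_x$. It is a $3$-flat, and $\tilde F\cap W_x$ is the lift of $Y_x$. In particular $W_x$ determines four affinely independent points of $F_x$, so a given flat equals $W_x$ for $\lessapprox R$ points $x\in E'$.

Project $\R^7$ linearly onto $\R^4$ so that every affinely independent set of at most five points of $\tilde F$ remains independent. The distinct flats $W_x$ become distinct hyperplanes and acquire no new points. By \eqref{eq:nondeg}, Proposition \ref{prop:known}$(ii)$ applies to them. Summing over dyadic $k\gtrsim\delta|F|$ in \eqref{eq:popular}, we obtain
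\[
I\lessapprox R\sum_kk\big(|F|^4k^{-5}+|F|^3k^{-3}\big)\lesssim R\,(\delta^{-4}+\delta^{-2}|F|).\qedhere
\]
\end{proof}

\begin{remark}
Dense configurations do exist. In Lenz's construction, $E$ and $F$ lie on concentric spheres in orthogonal subspaces, and $\delta=1$. However, for $2\le i\le d-2$ the powers of $R$ in $(i)$, with $j=i$, and in $(iii)$ multiply to $R^{d-4}$, while \eqref{eq:count1} allows $R^{d-2}$. This margin will absorb the unfavourable powers of $\delta$.
\end{remark}

\section{Configurations of small density}\label{sec:circle}
Let $G(x):=e^{-\pi|x|^2/R^2}$. In the next proposition, $(ii)$ is Kloosterman's refinement, as in \cite{Ma}, and $(iii)$ follows the ideas of \cite{MSW,Io}. The use of high moments as in $(iv)$ goes back to Bourgain; see \cite{KLM2}.

\begin{proposition}\label{prop:kernel}
Let $d\ge4$, $1\le X\le R/2$ and $R^2/4<n\le R^2$. There are real kernels $H=H_{n,R,X}$ on $\Z^d$ with the following properties.
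\begin{enumerate}
\item $\one_{S_n}(x)\le2e^\pi\big(H(x)+2XR^{-2}(1+\log X)\,G(x)\,\tau_X(|x|^2-n)\big)$.
\item $\|f*H\|_2\lessapprox R^mX^{-\frac{m-1}2}\|f\|_2$.
\item If $d\ge5$, the operator $H_X^*f:=\sup_{R\ge2X}\sup_nR^{-m}|f*H_{n,R,X}|$ satisfies
\[
\|H_X^*f\|_2\lesssim X^{-\frac{m-2}2}\log(2X)\|f\|_2 .
\]
\item If $d\ge5$, $s\ge1$ is an integer and $X^s\le R^2$, then
\[
\sum_xG(x)\tau_X(|x|^2-n)^s\lesssim_sR^d(\log2X)^{2^s}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: The kernel.} We use the Farey dissection of $\R/\Z$ of order $R$; see \cite[Chapter 20]{IK}. The arc about a reduced fraction $a/k$, $k\le R$, consists of the points $t=a/k+z/R^2$ with
\begin{equation}\label{eq:farey}
-\frac{R^2}{k(k+k')}\le z\le\frac{R^2}{k(k+k'')}.
\end{equation}
Here $k',k''\in(R-k,R]$ satisfy $k'\equiv\bar a$ and $k''\equiv-\bar a\pmod k$, where $\bar a$ is the inverse of $a$. The range \eqref{eq:farey} contains $|z|\le R/(2k)$ and is contained in $|z|\le R/k$.

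Put $[z]:=\max(1,|z|)$. Let $\mathfrak M$ be the set of $t$ with $k[z]\le X$ and let $\mathfrak m$ be its complement. Both sets are symmetric under $t\mapsto-t$, and $|\mathfrak M|\le2X^2/R^2\le\frac12$. Define
\[
H(x):=G(x)\int_{\mathfrak m}e\big(t(|x|^2-n)\big)\,dt .
\]
On $S_n$ we have $H\ge e^{-\pi}/2$. If $h=|x|^2-n\ne0$, the integral over $\mathfrak m$ is minus the integral over $\mathfrak M$. Since the Ramanujan sum $c_k(h)$ satisfies $|c_k(h)|\le\gcd(k,h)$,
\[
\Big|\int_{\mathfrak M}e(th)\,dt\Big|\le\frac{2X}{R^2}\sum_{k\le X}\frac{\gcd(k,h)}k\le\frac{2X}{R^2}(1+\log X)\,\tau_X(h).
\]
This proves $(i)$.

\emph{Step 2: Poisson summation.} For $t=a/k+z/R^2$, let $T_R=T_{R,a/k,z}$ be convolution with $R^{-d}G(x)e(t|x|^2)$. Put $w:=1-2iz$. By Poisson summation, the multiplier of $T_R$ is
\begin{equation}\label{eq:poisson}
w^{-\frac d2}\sum_{\nu\in\Z^d}g(a,\nu;k)\,e^{-\pi R^2|\xi-\nu/k|^2/w},\qquad g(a,\nu;k):=k^{-d}\sum_{b\in(\Z/k\Z)^d}e\Big(\frac{a|b|^2+\nu\cdot b}k\Big).
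\end{equation}
The Gauss sums satisfy $|g(a,\nu;k)|\le(2/k)^{d/2}$, and $|g(a,\nu;k)|=k^{-d/2}$ for odd $k$. Also $\operatorname{Re}(1/w)=|w|^{-2}$ and $[z]\le|w|\le\sqrt5[z]$. Hence, for $k[z]\le R$, the absolute values of the Gaussian factors in \eqref{eq:poisson} sum to $O(1)$. We also note that
\begin{equation}\label{eq:zint}
\int_{k[z]>X}[z]^{-\frac d2}\,dz\lesssim\min(1,k/X)^{\frac d2-1}.
\end{equation}

\emph{Step 3: Proof of $(ii)$.} We insert \eqref{eq:poisson} in the multiplier of $H$ and sum over $a$ first. For fixed $k$ and $z$, condition \eqref{eq:farey} restricts $\bar a$ to an interval modulo $k$. Expanding the indicator of this interval in additive characters bounds the sum over $a$ by $O(\log2k)$ times the maximum, over $b$ and $\nu$, of
\[
\Big|\sum_{a\in(\Z/k\Z)^\times}g(a,\nu;k)\,e\Big(\frac{b\bar a-na}k\Big)\Big| .
\]
By the Chinese remainder theorem, this sum factors into sums of the same form modulo the prime powers in $k$, with $n$ multiplied by a unit. For a prime modulus $\varpi\nmid2n$, completing the square shows that the factor has absolute value $\varpi^{-d/2}$ times that of a Kloosterman or Sali\'e sum. It is therefore at most $2\varpi^{(1-d)/2}$, by the bounds of Weil and Sali\'e \cite[Chapters 11 and 12]{IK}. We estimate all the other factors trivially.

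Let $\kappa(k)$ be the product of the moduli of those other factors. The complete sum is then $O(\tau(k)k^{(1-d)/2}\kappa(k)^{1/2})$. Each $\kappa(k)$ is a squarefull number times a divisor of $2n$. Summing over numbers $\kappa$ of this form gives
\[
\sum_{k\le Y}\kappa(k)^{\frac12}\le Y\sum_{\kappa\le Y}\kappa^{-\frac12}\lesssim\tau(2n)\,Y\log(2Y).
\]
By \eqref{eq:zint} and dyadic summation, the multiplier of $H$ is
\[
\lessapprox R^m\sum_{k\le R}k^{\frac{1-d}2}\kappa(k)^{\frac12}\min(1,k/X)^{\frac d2-1}\lessapprox R^mX^{\frac{3-d}2}.
\]

\emph{Step 4: Proof of $(iii)$.} By the triangle inequality,
\[
H_X^*f\le\sum_{k\ge1}\ \sum_{a\in(\Z/k\Z)^\times}\int_{k[z]>X}\ \sup_{R\ge k[z]}|T_{R,a/k,z}f|\,dz .
\]
We claim that the supremum has $\ell^2$ norm $\lesssim(k[z])^{-d/2}\log(2[z])\|f\|_2$. Integrating in $z$ and summing over $a$ and $k$ then gives the bound $X^{2-d/2}\log(2X)\|f\|_2$, because $d\ge5$.

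Fix $a,k,z$. Let $\nu(\xi)$ be the lattice point nearest to $k\xi$, and put $\beta:=|\xi-\nu(\xi)/k|$. Let $P$ be the operator with the bounded periodic multiplier $k^{d/2}g(a,\nu(\xi);k)$. Let $U_R$ be convolution with $(k/R)^dG\one_{k\Z^d}$, whose multiplier is $\sum_\nu e^{-\pi R^2|\xi-\nu/k|^2}$. The Hardy--Littlewood maximal theorem on the cosets of $k\Z^d$ gives $\|\sup_{R\ge k}|U_RPf|\|_2\lesssim\|f\|_2$.

Separating the term $\nu=\nu(\xi)$ in \eqref{eq:poisson} from the others, we see that the multiplier of $(kw)^{d/2}T_R-U_RP$ is
\[
\lesssim\min\big(R^2\beta^2,\ e^{-\pi R^2\beta^2/|w|^2}\big)+e^{-cR^2/(k|w|)^2}
\]
for some $c>0$. The squares of these bounds, summed over dyadic $R\ge k[z]$, are $O(\log(2[z]))$ uniformly in $\xi$. Bounding the supremum of the differences by their square function and applying Plancherel's theorem proves the claim.

\emph{Step 5: Proof of $(iv)$.} Since $|S_j|\lesssim j^{m/2}$, the sum is $\lesssim R^m\sum_{j\ge0}e^{-j/R^2}\tau_X(j-n)^s$. Expand the power as a sum over $s$-tuples of divisors. A tuple with least common multiple $L\le X^s\le R^2$ confines $j$ to one class modulo $L$, and so contributes $O(R^2/L)$ to the sum over $j$. The total is
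\[
\lesssim R^d\sum_{L\le X^s}\frac{\tau(L)^s}L\lesssim_sR^d(\log2X)^{2^s}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:small}
Every configuration at scale $R$ satisfies
\[
\delta^2|E||F|\lessapprox R^{2m}\min(R,\delta R^2)^{-\mu},
\]
with $\mu=m-1$ if $d\ge4$ and $n(\cdot)$ is constant, and with $\mu=m-2$ if $d\ge5$.
\end{proposition}

\begin{proof}
Fix $\eps>0$; we may assume that $R$ is large. If $\delta\le R^{-2+\eps}$, the claim holds with a loss $R^{O(\eps)}$ because $|E||F|\lesssim R^{2d}$. Otherwise take $X:=\min(R/2,\delta R^{2-\eps})\ge1$. Proposition \ref{prop:kernel}, the divisor bound and the Cauchy--Schwarz inequality give
\[
I\lessapprox R^mX^{-\mu/2}(|E||F|)^{\frac12}+XR^{-2}|E||F| .
\]
The last term is at most $R^{-\eps}I$ and can be absorbed on the left. It remains to square and divide by $|E||F|$.
\end{proof}

\section{Proof of Theorem \ref{thm:single}}\label{sec:single}
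We first prove \eqref{eq:count1}. Let $n(\cdot)$ be constant and put $B:=\delta^{\frac m2+2}|E||F|$. We must show that $B\lessapprox R^m$. The roles of $E$ and $F$ are symmetric.

\emph{Step 1: Small density.} If $\delta\le R^{-2}$, the bound follows from $|E||F|\lesssim R^{2d}$. If $R^{-2}\le\delta\le R^{-1}$, Proposition \ref{prop:small} gives
\[
B\lessapprox R^m(\delta R^2)^{1-\frac m2}\le R^m .
\]
If $R^{-1}\le\delta\le R^{-2/m}$, it gives $B\lessapprox\delta^{m/2}R^{m+1}\le R^m$. From now on we assume that
\begin{equation}\label{eq:dense}
\delta^{-m/2}\le R .
\end{equation}

\emph{Step 2: Large density, $d\ge5$.} Let $i$ be the index in Proposition \ref{prop:structure}. If $i\le m$, we multiply $(i)$, with $j=i$, by $(iii)$ and obtain
\[
B\lessapprox\delta^{\frac m2-i}R^{m-\min(i,2)} .
\]
For $i=0$ this is at most $R^m$. For $1\le i\le m$ it is at most $\delta^{-m/2}R^{m-1}\le R^m$, by \eqref{eq:dense}.

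If $i>m$, then $(i)$ with $j=m$ gives $\delta^{m+1}|E|\lessapprox1$. We repeat the argument with $E$ and $F$ exchanged. Either we are done, or $\delta^{m+1}|F|\lessapprox1$ as well. In the second case
\[
B\lessapprox\delta^{-3m/2}\le R^3\le R^m .
\]

\emph{Step 3: Large density, $d=4$.} Here $B=\delta^3|E||F|$ and $\delta\ge R^{-1}$. We may assume that $|E|\le|F|$. Three distinct points on a sphere are affinely independent. The centres of all spheres of radius $\sqrt n$ through them therefore lie in a $2$-flat, and by Lemma \ref{lem:flat} only $\lessapprox1$ of these centres are lattice points. Proposition \ref{prop:known}$(i)$ gives
\[
I\lessapprox|E|^{\frac9{11}}|F|^{\frac8{11}}+|F| .
\]
If the second term dominates, then $\delta|E|\lessapprox1$. Since $\delta|F|\le|S_n|\lessapprox R^2$, we get $B\lessapprox R^2$. If the first term dominates, then $(|E||F|)^{5/2}\le|E|^2|F|^3\lessapprox\delta^{-11}$, so $B\lessapprox\delta^{-7/5}\le R^2$. This completes the proof of \eqref{eq:count1}.

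\emph{Step 4: From sets to functions.} Let $p_0:=\frac{d+2}d$ and $R^2/4<n\le R^2$. For sets $E,F$ in a cube of side $3R$, put $\sigma:=|E||F|/(3R)^{2d}\le1$. Then \eqref{eq:count1} reads
\begin{equation}\label{eq:sets}
\sum_{y\in F}A_n\one_E(y)\lessapprox R^d\sigma^{1/p_0}.
\end{equation}
Let $f,g\ge0$ be supported in such a cube. Values smaller than $(3R)^{-d}$ times the maximum are dominated by a constant function whose $\ell^{p_0}$ norm is no larger than that of the original function. The other values fall into $O(\log2R)$ dyadic level sets. Hence \eqref{eq:sets} gives
\[
\sum_yA_nf(y)g(y)\lessapprox R^{d-2d/p_0}\|f\|_{p_0}\|g\|_{p_0}.
\]
For general $f,g$, we apply this to $|f|\one_{3Q}$ and $|g|\one_Q$ and sum over the dyadic cubes $Q$ of side $R$. As $p_0\le2$, we obtain \eqref{eq:improving} for $p=p_0$.

The norm of $A_n$ is $O_\eps(n^\eps)$ on $\ell^1$ and on $\ell^\infty$, and at most $n^{-m/2}$ from $\ell^1$ to $\ell^\infty$. The point $(1/p_0,1/p_0')$ divides the triangle with vertices $(0,0),(1,1),(1,0)$ into three smaller triangles. On each of them, Riesz--Thorin interpolation gives one of the three terms of \eqref{eq:allnorms}.

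\emph{Step 5: Removal of the loss.} Let $d\ge6$ and $\eps>0$. We claim that
\begin{equation}\label{eq:sets2}
\sum_{y\in F}A_n\one_E(y)\lesssim_\eps R^d\sigma^{1/p_0-\eps}.
\end{equation}
Fix an integer $s>2/\eps$. If $R\le2\sigma^{-s}$, this follows from \eqref{eq:sets}. Otherwise we apply Proposition \ref{prop:kernel} with $X:=\sigma^{-1/m}$. We use $(iii)$ for the first term in $(i)$, and H\"older's inequality with $(iv)$ for the second. The left side of \eqref{eq:sets2} is then
\[
\lesssim R^d(\log2X)^{O_s(1)}\big(X^{-\frac{m-2}2}\sigma^{\frac12}+X\sigma^{1-\frac1s}\big)\lesssim R^d\sigma^{\frac{m-1}m-\eps}.
\]
Since $\frac{m-1}m\ge\frac1{p_0}$ for $m\ge4$, the claim follows.

Now let $p_0<p\le2$. If $\av{f}_{3Q,p}=1$, then $|f|\one_{3Q}\le\sum_{j\ge0}2^{j+1}\one_{E_j}$, where $E_0=3Q$ and $E_j=\{x\in3Q:|f(x)|>2^j\}$ for $j\ge1$. These sets satisfy $|E_j|\le2^{-jp}|3Q|$. We decompose $g$ in the same way and apply \eqref{eq:sets2}. The double series converges once $p(1/p_0-\eps)>1$. Summing over $Q$ as in Step 4 finishes the proof.\qed

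\section{The maximal function: Proof of Theorem \ref{thm:max}}\label{sec:max}
Throughout this section $d\ge6$, so that $m\ge4$.

\begin{proposition}
Every configuration at scale $R$ satisfies \eqref{eq:count2}.
\end{proposition}

\begin{proof}
Put $K:=\delta|E|=I/|F|$, and note that $K\lesssim R^m$. We must show that
\[
T:=R^{-d}\delta^{\frac d2}K^{\frac dm}|F|=R^{-d}\delta^{\frac m2}K^{\frac2m}\cdot\delta^2|E||F|\lessapprox1 .
\]

\emph{Step 1: Small density.} If $\delta\le R^{-2}$, the bound follows from $|F|\lesssim R^d$. If $R^{-2}\le\delta\le R^{-1}$, Proposition \ref{prop:small} gives $T\lessapprox(\delta R^2)^{2-m/2}\le1$. In the remaining case $\delta\ge R^{-1}$, it gives
\begin{equation}\label{eq:T}
T\lessapprox\delta^{\frac m2}K^{\frac2m}.
\end{equation}

\emph{Step 2: Large density.} Let $i$ be the index in Proposition \ref{prop:structure}. If $i\ge m$, then $K\lessapprox\delta^{-m}$, and \eqref{eq:T} gives $T\lessapprox\delta^{m/2-2}\le1$.

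If $i<m$, then $K\lessapprox\delta^{-i}R^{m-i}$ and $|F|\lesssim\delta^{-1}R^i$. Inserting these bounds in \eqref{eq:T} and in the definition of $T$, respectively, we get
\[
T\lessapprox\delta^{\frac m2-\frac{2i}m}R^{\frac{2(m-i)}m}\qquad\text{and}\qquad T\lessapprox\delta^{\frac m2-\frac{id}m}R^{-\frac{2i}m}.
\]
In the geometric mean with weights $\frac im$ and $1-\frac im$ the powers of $R$ cancel, leaving
\[
T\lessapprox\delta^{\frac m2-\frac{i(d-i)}m}.
\]
This suffices if $2i(d-i)\le m^2$. That inequality holds for every $i$ when $d\ge7$, since then $d^2/2\le m^2$. It also holds when $d=6$ and $i\le2$.

\emph{Step 3: The case $d=6$, $i=3$.} Parts $(ii)$ and $(iv)$ of Proposition \ref{prop:structure}, together with $\delta\ge R^{-1}$, give
\[
I\lessapprox R\delta^{-4}+R^4\delta^{-3}\lesssim R^4\delta^{-3}.
\]
Since $K\lesssim R^4$, we conclude that $T=R^{-6}\delta^3K^{1/2}I\lessapprox1$.
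\end{proof}

We next remove the loss $R^\eps$, and at the same time allow the scale to vary from point to point. Fix a dyadic cube $Q_0$. Suppose that each $y\in Q_0$ is assigned a scale $R(y)\le\ell(Q_0)$ and an integer $n(y)\in(R(y)^2/4,R(y)^2]$, and write $Lf(y):=A_{n(y)}f(y)$. Call a dyadic cube $Q\subset Q_0$ \emph{active} if it contains a point $y$ with $R(y)\le\ell(Q)$. In particular, $Q_0$ is active.

\begin{proposition}\label{prop:multi}
Let $p,q$ be as in the first part of Theorem \ref{thm:max}. If $\av{f}_{3Q,p}\le1$ for every active cube $Q$, then $\av{Lf}_{Q_0,q}\lesssim1$.
\end{proposition}

\begin{proof}
Put $q_0:=\frac{d^2}{2m}=\frac d2+\frac dm$. Let $E\subset3Q_0$ satisfy $|E\cap3Q|\le\alpha|Q|$ for every active $Q$, where $0<\alpha\le3^d$. We claim that, for small $\eps>0$,
\begin{equation}\label{eq:claim}
\av{L\one_E}_{Q_0,q_0}^{q_0}\lesssim_\eps\alpha^{\frac d2-O(\eps)}.
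\end{equation}
Since $L\one_E\lesssim1$, we may assume that $\alpha$ is small. The points where $L\one_E\le\alpha^{1-\eps}$ contribute an acceptable amount, because $q_0\ge d/2$. Only $O(\log(1/\alpha))$ dyadic levels remain. It is therefore enough to show that $F:=\{y\in Q_0:L\one_E(y)>\lambda\}$ satisfies
\begin{equation}\label{eq:level}
\lambda^{q_0}|F|\lesssim\alpha^{\frac d2-O(\eps)}|Q_0|\qquad\text{for }\alpha^{1-\eps}\le\lambda\lesssim1 .
\end{equation}
Fix an integer $s>2/\eps$.

\emph{Step 1: Small scales.} Let $R\le2\alpha^{-s}$, and let $Q\subset Q_0$ be a dyadic cube of side $R$ such that $F_Q:=\{y\in F\cap Q:R(y)=R\}$ is nonempty. Then $Q$ is active. The configuration formed by $E\cap3Q$ and $F_Q$ has $K:=I/|F_Q|\gtrsim\lambda R^m$ and $\delta\ge K/(\alpha R^d)$. Applying \eqref{eq:count2} with $\eps/s$ in place of $\eps$ gives
\[
\lambda^{q_0}|F_Q|\lesssim\alpha^{\frac d2-\eps}|Q| .
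\]
We sum over $Q$ and over the $O(\log(1/\alpha))$ values of $R$. This proves \eqref{eq:level} for the points with $R(y)\le2\alpha^{-s}$.

\emph{Step 2: Large scales.} Let $F'$ be the rest of $F$, and put $X:=\lambda\alpha^{\eps-1}\in[1,1/\alpha]$. Take $y\in F'$ and $R=R(y)$, so that $X\le R/2$ and $X^s\le R^2$. All dyadic cubes $Q\subset Q_0$ that contain $y$ and have side at least $R$ are active. As $E\subset3Q_0$, it follows that $\sum_{x\in E}G(y-x)\lesssim\alpha R^d$. By H\"older's inequality and Proposition \ref{prop:kernel}$(i)$ and $(iv)$,
\[
\lambda<L\one_E(y)\lesssim H_X^*\one_E(y)+X\alpha^{1-\frac1s}(\log2X)^{O_s(1)} .
\]
The last term is at most $\lambda\alpha^{\eps/2}(\log(2/\alpha))^{O_s(1)}$, and it can be absorbed since $\alpha$ is small. Hence $H_X^*\one_E\gtrsim\lambda$ on $F'$. Proposition \ref{prop:kernel}$(iii)$ and the inequality $X^{2-m}\le X^{-m/2}$ now give
\[
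\lambda^{q_0}|F'|\lesssim\lambda^{q_0-2}X^{-\frac m2}(\log2X)^2\,\alpha|Q_0|\lesssim\lambda^{\frac2m}\alpha^{\frac d2-O(\eps)}|Q_0| .
\]
This proves \eqref{eq:level}, and with it \eqref{eq:claim}.

\emph{Step 3: General functions.} Let $\theta:=\min(\frac md,\frac d{2q})$. The hypotheses on $p$ and $q$ imply that $p\theta>1$. From \eqref{eq:claim} we get
\[
\av{L\one_E}_{Q_0,q}\lesssim\alpha^{\theta-O(\eps)},
\]
by H\"older's inequality if $q\le q_0$, and by the bound $L\one_E\lesssim1$ if $q\ge q_0$. Only the values of $f$ on $3Q_0$ matter. There $|f|\le1+\sum_{j\ge0}2^{j+1}\one_{E_j}$, where $E_j:=\{x\in3Q_0:|f(x)|>2^j\}$. The set $E_j$ is admissible with $\alpha=3^d2^{-jp}$. For small $\eps$ we conclude that
\[
\av{Lf}_{Q_0,q}\lesssim1+\sum_{j\ge0}2^{j(1-p\theta+O(\eps))}\lesssim1 .\qedhere
\]
\end{proof}

We can now finish the proof of Theorem \ref{thm:max}. First take $R(y)=\ell(Q_0)=R$ for every $y$, and choose $n(y)$ to attain $M_Rf(y)$. The only active cube is $Q_0$, so Proposition \ref{prop:multi} gives
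\[
\|M_Rf\|_{\ell^q(Q_0)}\lesssim R^{\frac dq-\frac dp}\|f\|_{\ell^p(3Q_0)} .
\]
Summing over $Q_0$ and using $p\le q$ proves \eqref{eq:local}.

For \eqref{eq:sparse} we use a stopping time, as in \cite{La,KLM}. Write $M^Qf:=\one_Q\sup_{R\le\ell(Q)}M_Rf$. The \emph{children} of $Q_0$ are the maximal dyadic cubes $Q\subset Q_0$ with $\av{f}_{3Q,p}>C_0\av{f}_{3Q_0,p}$. If $C_0$ is large, the weak type $(1,1)$ of the Hardy--Littlewood maximal function shows that they cover at most half of $Q_0$.

For $y\in Q_0$, choose $R(y)$ and $n(y)$ to maximize $|A_nf(y)|$ among the scales $R\le\ell(Q_0)$ that exceed the side of the child containing $y$. If no child contains $y$, all scales $R\le\ell(Q_0)$ are allowed. Then no active cube is contained in a child, so every active $Q$ satisfies $\av{f}_{3Q,p}\le C_0\av{f}_{3Q_0,p}$. Proposition \ref{prop:multi} and H\"older's inequality give
\[
\sum_yM^{Q_0}f(y)|g(y)|\le C|Q_0|\av{f}_{3Q_0,p}\av{g}_{Q_0,q'}+\sum_{Q\text{ a child}}\ \sum_yM^Qf(y)|g(y)| .
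\]
Since $f$ and $g$ have finite support, there is a scale $R_0$ such that $M_Rf$ vanishes on the support of $g$ for all $R>R_0$. We start from the dyadic cubes of side $R_0$ that meet this support, and iterate. The process terminates, the cubes it selects form a sparse family, and \eqref{eq:sparse} follows.

It remains to prove necessity. Let $p<q$, and let $f,g\ge0$ be supported in $\{|x|\le R\}$, with supports at distance at least $R/2$ from each other. Only cubes with $\ell(Q)\gtrsim R$ contribute to the right side of \eqref{eq:sparse}. There are $O(1)$ of them at each scale, and each contributes at most $|Q|^{1/q-1/p}\|f\|_p\|g\|_{q'}$. Thus either of \eqref{eq:local} and \eqref{eq:sparse} implies
\[
\sum_yM_Rf(y)g(y)\lesssim R^{\frac dq-\frac dp}\|f\|_p\|g\|_{q'} .
\]
We test this on the two standard examples. Taking $f=\one_{\{0\}}$ and $g=\one_{\{R/2<|y|\le R\}}$ gives $R^2\lesssim R^{d-d/p}$, so $p\ge\frac d{d-2}$. Taking $f=\one_{S_{R^2}}$ and $g=\one_{\{0\}}$ gives $1\lesssim R^{d/q-2/p}$, so $q\le\frac{dp}2$.\qed

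\end{document}
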